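\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\title{On the Cheeger--Tian problem on hyperK\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} We prove an $\eps$-regularity theorem for the averaged $L^2$ norm of the curvature on hyperK\"ahler manifolds of any dimension, with no lower bound on the volume. For these metrics this settles the problem of Cheeger and Tian on collapsed curvature estimates above dimension four, in the strongest form that product examples allow. In dimension at least six the estimate fails for every other Ricci-flat holonomy group. It follows that on any compact irreducible hyperK\"ahler manifold of dimension $4n$ and unit volume, the curvature is at most $s^{-2}$ outside a set of volume $C(n)s^4$. We also show that complete non-compact irreducible hyperK\"ahler manifolds have volume growth at least $r^n$.

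\tableofcontents

\section{Introduction}

The basic curvature estimate for collapsed Einstein four-manifolds is due to Cheeger and Tian \cite{CT06}. For a ball with compact closure in a Ricci-flat four-manifold, with curvature tensor $R$, it reads
\begin{equation}\label{ct}
\int_{B_r(p)}|R|^2\le\eps\quad\Longrightarrow\quad \sup_{B_{r/2}(p)}|R|\le Cr^{-2}.
\end{equation}
The constants are absolute, however small the volume of the ball may be. At the end of that paper they raised the problem of finding a version in higher dimensions.

Here we solve this problem for hyperK\"ahler metrics. Nothing is assumed about the volume, the topology or the way in which the metric degenerates, and the dependence on the volume is optimal, cf.\ Remark \ref{product}. We write $V(p,r)=\vol B_r(p)$ and use the scale invariant energy
\begin{equation}
E(p,r)=\frac{r^4}{V(p,r)}\int_{B_r(p)}|R|^2 .
\end{equation}
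The curvature radius $r_x$ is the supremum of those $r$ for which $B_r(x)$ has compact closure and $|R|\le r^{-2}$ on $B_r(x)$.

\begin{theorem}\label{main}
For every $n$ there are constants $\eps,C>0$ with the following property. Let $(M,I,J,K,g)$ be a hyperK\"ahler manifold of real dimension $4n$ and let $B_r(p)$ have compact closure.
\begin{itemize}
\item[(a)] If $E(p,r)\le\eps$, then
\begin{equation}\label{epsreg}
\sup_{B_{r/2}(p)}|R|^2\le \frac{C}{V(p,r)}\int_{B_r(p)}|R|^2 .
\end{equation}
\item[(b)] Whatever the value of $E(p,r)$, for $0<s\le r/8$ we have
\begin{equation}\label{codim}
\vol\{x\in B_{r/2}(p) : r_x<s\}\le Cs^4\int_{B_r(p)}|R|^2 .
\end{equation}
\end{itemize}
\end{theorem}

The use of the average needs an explanation. The direct extension of (\ref{ct}) to Einstein manifolds of higher dimension, conjectured in \cite{CT06}, was disproved by Ge and Jiang \cite{GJ17}. The obstacle is already visible on hyperK\"ahler products. In terms of $E$, the threshold in (\ref{ct}) tends to infinity as the ball collapses. Above dimension four, products with small tori force any threshold to stay bounded. What remains of the question is whether it stays away from zero. We formulate this as follows.

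\begin{problem}\label{prob}
Let $G\subset SO(m)$ be one of the groups $SO(m)$, $SU(m/2)$, $Sp(m/4)$, $G_2$, $Spin(7)$. Are there $\eps,C>0$, depending only on $m$, such that $E(p,r)\le\eps$ implies $|R|\le Cr^{-2}$ on $B_{r/2}(p)$, for all Ricci-flat metrics with holonomy contained in $G$?
\end{problem}

Theorem \ref{main} and Remark \ref{calabi} give the full answer for $m\ge6$: it is positive exactly for $G=Sp(m/4)$. For $m=4$ the answer is positive by Anderson \cite{A92}, and (\ref{ct}) is stronger. We do not decide the case $m=5$.

Let us describe what was known in higher dimensions. Moser iteration, as in \cite{A92}, gives a curvature bound when the average of $|R|^{m/2}$ is small. For $m>4$, however, it is the $L^2$ norm that characteristic classes control. The $L^2$ theory of Cheeger, Colding and Tian \cite{CCT02,Ch03,CT05} needs a lower volume bound, and its $\eps$-regularity theorems also need the ball to be close to a cone with $m-4$ Euclidean directions. After the codimension four theorem of Cheeger and Naber \cite{ChN15}, Jiang and Naber \cite{JN21} bounded the left hand side of (\ref{codim}) by a multiple of $s^4$ for all Einstein metrics, with a constant depending on a lower volume bound. In the collapsed case, Naber and Zhang \cite{NZ16} obtained $\eps$-regularity under hypotheses on the local fundamental group and on the Gromov--Hausdorff model of the ball. Collapsing hyperK\"ahler four-manifolds were analysed by Sun and Zhang \cite{SZ24}, starting from (\ref{ct}). In higher dimensions the hyperK\"ahler results concern particular families, such as metrics shrinking the fibres of an abelian fibration \cite{GTZ13} and polarized maximal degenerations \cite{EM26}. To our knowledge, for $n\geq2$ Theorem \ref{main}(a) is new even under a lower volume bound.

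The missing tool was a monotonicity formula for $E$. The Levi-Civita connection of a Ricci-flat metric is Yang--Mills, but Price's formula \cite{P83} has error terms involving the curvature of the base, which here is the unknown. Hamilton's heat kernel version \cite{H93a,H93b} is free of error terms under non-negative sectional curvature, and a Ricci-flat metric of this kind is flat.

We get around this with the idea behind the solution of the quaternionic Monge--Amp\`ere equation by Dinew and Sroka \cite{DS23}. They found that in estimates for the quaternionic Hessian $\pa\pa_J\phi$ the curvature of a hyperK\"ahler metric drops out. The hyperK\"ahler condition can therefore replace the non-negativity of the bisectional curvature, although the curvature itself has no sign. We apply their observation to the heat equation and use the outcome to estimate the background metric itself.

The proof has three steps. In Section 3 we prove a local matrix Harnack inequality for the quaternionic part of the Hessian of a solution to the heat equation. It is modelled on Hamilton's inequality \cite{H93a} and its K\"ahler version due to Cao and Ni \cite{CN05}. The stress-energy tensor of a hyperK\"ahler curvature sees only this part of the Hessian. In Section 4 this lets us follow the scheme of Hamilton \cite{H93b} and Ni \cite{N04} and prove $E(p,s)\le C(n)E(p,r)$ for $s\le r$. In Section 5 we conclude by Schoen's point selection argument \cite{S84}, as Nakajima did for Yang--Mills connections \cite{Na88}.

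Theorem \ref{main} is particularly effective on compact manifolds, where the energy is bounded a priori by results of Hitchin and Sawon \cite{HS01} and of Jiang \cite{J23}. We call a connected hyperK\"ahler manifold irreducible if its holonomy group is $Sp(n)$.

\begin{proposition}\label{compact}
Let $M$ be a compact irreducible hyperK\"ahler manifold of dimension $4n$ and volume one. Then for all $s>0$
\begin{equation}
\vol\{x\in M: r_x<s\}\le C(n)s^4 .
\end{equation}
\end{proposition}

The constant involves neither the diameter, nor the K\"ahler class, nor the deformation type. Consequently, whenever the diameter is large, nearly all of $M$ is collapsed with locally bounded curvature in the sense of Cheeger and Gromov \cite{CG90}.

\begin{proposition}\label{thin}
Let $M$ be as in Proposition \ref{compact}, with diameter $D$. Then for $0<\theta\le1$
\begin{equation}
\vol\{x\in M:\inj_x\ge\theta r_x\}\le C(n)\,\theta^{-4}D^{-1/n}.
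\end{equation}
\end{proposition}

On non-compact manifolds we obtain a counterpart of Ni's gap theorem \cite{N12} for K\"ahler metrics of non-negative bisectional curvature.

\begin{proposition}\label{gap}
A complete, connected hyperK\"ahler manifold with $\liminf_{r\to\infty}E(p,r)<\eps$ is flat.
\end{proposition}

The same Harnack computation also limits how much a hyperK\"ahler manifold can collapse at infinity.

\begin{theorem}\label{growth}
Let $M$ be a complete, non-compact, irreducible hyperK\"ahler manifold of dimension $4n$ and let $p\in M$. There is $c>0$ such that $V(p,r)\ge cr^n$ for all $r\ge1$. If $n\ge2$, then moreover $\int_M|R|^2=\infty$.
\end{theorem}

For general Ricci-flat metrics the volume may grow only linearly. Theorem \ref{growth} extends the non-existence of irreducible asymptotically cylindrical hyperK\"ahler manifolds above dimension four, cf.\ \cite{HHN15}, and needs no model at infinity. Its K\"ahler prototype is the theorem of Chen and Zhu \cite{CZ05} on positive bisectional curvature, and we borrow their integration by parts.

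\section{Preliminaries}

This section fixes the notation, records the curvature identities we need and derives Propositions \ref{compact}--\ref{gap} from Theorem \ref{main}. Unless stated otherwise, $c$, $C$, $C_j$ are positive constants depending only on $n$. Components are taken in an orthonormal frame and repeated indices are summed. On all tensors we put $\Delta=\nabla_a\nabla_a$ and $\Box=\pa_t-\Delta$.

\subsection{HyperK\"ahler geometry}

A hyperK\"ahler manifold carries parallel orthogonal complex structures $I$, $J$, $K$ with $IJ=K=-JI$. They act from the left. The metric is Ricci-flat, and for $L\in\{I,J,K\}$
\begin{equation}\label{inv}
R(LX,LY,Z,W)=R(X,Y,Z,W)=R(X,Y,LZ,LW).
\end{equation}
Our sign convention is that $R(X,Y,X,Y)$ is the sectional curvature for orthonormal $X,Y$.

For a symmetric $2$-tensor $h$ put $(h^2)_{ab}=h_{ac}h_{bc}$ and
\begin{equation}
h^{\hh}=\frac14\sum_{L\in\{1,I,J,K\}}h(L\cdot,L\cdot).
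\end{equation}
We call $h$ hyperhermitian if $h=h^\hh$. The map $h\mapsto h^\hh$ is the orthogonal projection onto such tensors. It commutes with $\nabla$ and preserves traces and non-negativity.

A hyperhermitian $h$ defines the form $\Omega_h=h(J\cdot,\cdot)+\sqrt{-1}\,h(K\cdot,\cdot)$, which has type $(2,0)$ for $I$. The form $\Omega=\Omega_g$ is closed. If $h=(\nabla^2f)^\hh$ and $X,Y$ have type $(1,0)$, then
\[
\Omega_h(X,Y)=2h(JX,Y)=\nabla^2f(JX,Y)-\nabla^2f(X,JY).
\]
In other words
\begin{equation}\label{exact}
\Omega_h=\pa\beta,\qquad \beta=-(df\circ J)^{1,0}.
\end{equation}
Up to conventions this is the quaternionic Hessian $\pa\pa_Jf$ of \cite{AV06,DS23}.

\subsection{The curvature tensor}

The first lemma expresses in real terms the cancellation exploited in \cite{DS23}. Identities of this kind go back to Berger, cf.\ \cite{KLZ08}.

\begin{lemma}\label{cancel}
For all tangent vectors $X,Y,Z$ we have $\sum_{L\in\{1,I,J,K\}}R(LX,Y,LX,Z)=0$.
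\end{lemma}

\begin{proof}
The first Bianchi identity and (\ref{inv}) give
\begin{align*}
R(X,IX,Y,IZ)&=-R(IX,Y,X,IZ)-R(Y,X,IX,IZ)\\
&=R(IX,Y,IX,Z)+R(X,Y,X,Z).
\end{align*}
Add the same identity with $JX$ in place of $X$. The left hand sides cancel, because $R(JX,IJX,\cdot,\cdot)=-R(JX,JIX,\cdot,\cdot)=-R(X,IX,\cdot,\cdot)$.
\end{proof}

Next we introduce the stress-energy tensor $S$ of the curvature:
\begin{equation}
A_{ab}=R_{acde}R_{bcde},\qquad |R|^2=\tr A,\qquad S=|R|^2g-4A .
\end{equation}

\begin{lemma}\label{stress}
The tensors $A$ and $S$ are hyperhermitian, $A\ge0$ and $0\le S\le|R|^2g$. For every smooth $u$ and every compactly supported Lipschitz $\chi$,
\begin{equation}\label{parts}
\int\chi\,\langle S,\nabla^2u\rangle=-\int S(\nabla\chi,\nabla u).
\end{equation}
\end{lemma}

\begin{proof}
We have $A(X,X)=\sum_c|R(X,e_c,\cdot,\cdot)|^2\ge0$. Computing $A(LX,LX)$ in the frame $Le_c$ and using (\ref{inv}) shows that $A$ is hyperhermitian. Its eigenvalues therefore have multiplicity at least four, so $0\le 4A\le(\tr A)g$.

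Since $g$ is Ricci-flat, $\nabla_aR_{acde}=0$. The second Bianchi identity then gives
\[
\nabla_aA_{ab}=R_{acde}\nabla_aR_{bcde}=R_{acde}\nabla_bR_{acde}-R_{acde}\nabla_cR_{abde}.
\]
Exchanging $a$ and $c$ shows that $R_{acde}\nabla_cR_{abde}=R_{acde}\nabla_aR_{bcde}$. Hence $\nabla_aA_{ab}=\frac14\nabla_b|R|^2$. So $S$ is divergence free, which is (\ref{parts}).
\end{proof}

\subsection{Consequences and examples}

Assume Theorem \ref{main} for the moment. Proposition \ref{gap} follows by applying (\ref{epsreg}) along radii $r_j\to\infty$ with $E(p,r_j)\le\eps$, which gives $|R|^2\le C\eps r_j^{-4}$ on $B_{r_j/2}(p)$.

\begin{proof}[Proof of Proposition \ref{compact}]
Hitchin and Sawon \cite{HS01} proved that a compact irreducible hyperK\"ahler manifold satisfies
\[
\Big(\int_M|R|^2\Big)^n=c_n\,\vol(M)^{n-1}\int_M\mathrm{td}^{1/2}(M),
\]
where $c_n>0$ depends only on $n$. Jiang \cite{J23} proved that the last integral is less than $1$ for $n\ge2$, and for a K3 surface it equals $1$. Thus $\int_M|R|^2\le C$ when the volume is one. Now use (\ref{codim}) with $r\ge8s$ so large that $B_{r/2}(p)=M$.
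\end{proof}

\begin{proof}[Proof of Proposition \ref{thin}]
As the total volume is one, we may assume that $D$ exceeds any fixed constant depending on $n$. Given $x$, choose $y$ with $\ell=d(x,y)\ge D/2$. Then $B_1(x)\subset B_{\ell+1}(y)\setminus B_{\ell-1}(y)$, and the Bishop--Gromov inequality gives
\[
V(x,1)\le1-\Big(\frac{\ell-1}{\ell+1}\Big)^{4n}\le\frac{16n}{D}.
\]
Suppose $\inj_x\ge\theta r_x$ and put $\varrho=\min(\theta r_x,1)$. On $B_\varrho(x)$ the sectional curvature is at most $\varrho^{-2}$, so G\"unther's inequality gives $V(x,\varrho)\ge c\varrho^{4n}$. Hence $\varrho\le CD^{-1/(4n)}<1$, and therefore $r_x\le C\theta^{-1}D^{-1/(4n)}$. Proposition \ref{compact} finishes the proof.
\end{proof}

Two examples show that the hypotheses of Theorem \ref{main} are the right ones.

\begin{remark}\label{product}
Let $X$ be the Eguchi--Hanson space and let $M=X\times T$, where $T$ is a flat hyperK\"ahler torus of dimension $4n-4>0$ and diameter at most one. Fix $p$ with $R(p)\ne0$. As $X$ has finite energy and Euclidean volume growth, $E(p,r)$ is bounded for $r\ge2$, uniformly in $T$, while $r^2|R|(p)\to\infty$. Shrinking $T$ makes $V(p,r)$ and every $\int_{B_r(p)}|R|^q$ as small as we like. So the threshold in (a) cannot tend to infinity under collapse. For large $s\le r/8$, both sides of (\ref{codim}) are comparable to $s^4\vol(T)$, so (b) is sharp as well.
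\end{remark}

\begin{remark}\label{calabi}
Calabi's metric \cite{C79} on the canonical bundle of $\mathbb{CP}^2$ is complete, with holonomy $SU(3)$, Euclidean volume growth and square integrable curvature. On its product with $\mathbb R^{m-6}$ we have $E(p,r)=O(r^{-2})$, although the metric is not flat. Thus for $m\ge6$ Problem \ref{prob} has a negative answer for $SO(m)$, $SU(m/2)$, $G_2$ and $Spin(7)$, all of which contain this $SU(3)$.
\end{remark}

\subsection{Technical results}

We need several standard local consequences of $\mathrm{Ric}\ge0$, none of which requires a lower volume bound. On a ball with compact closure the Bishop--Gromov inequality holds, and the distance $\rho$ from the centre satisfies $\Delta\rho^2\le8n$ in the barrier sense \cite{C58}. If $B_1(p)$ has compact closure, comparing consecutive small balls along a geodesic from $x$ to $p$ gives
\begin{equation}\label{chain}
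V(x,\tfrac1{100})\ge c\,V(p,1)\qquad\text{whenever } d(x,p)\le\tfrac34 .
\end{equation}
Put $Q_r(x,t)=B_r(x)\times[t-r^2,t]$. If $B_{5r}(x)$ has compact closure and $w\ge0$ satisfies $\Box w\le0$ on $Q_r(x,t)$, the mean value inequality \cite{LT91,SC02} states that
\begin{equation}\label{mv}
w(x,t)\le\frac{C}{r^2V(x,r)}\int_{Q_r(x,t)}w .
\end{equation}
Finally, if a tensor $T$ solves $\Box T=0$, then $\Box|T|^2=-2|\nabla T|^2\le 0$. Multiplying by the square of a Lipschitz cut-off function and integrating gives, for $r<r'$,
\begin{equation}\label{cacc}
\int_{Q_r(x,t)}|\nabla T|^2\le\frac{C}{(r'-r)^2}\int_{Q_{r'}(x,t)}|T|^2 .
\end{equation}

The next lemma is Hamilton's computation \cite{H93a}, projected to hyperhermitian tensors. No curvature term survives the projection.

\begin{lemma}\label{heat}
If $\Box u=0$ on an open subset of a hyperK\"ahler manifold, then
\begin{equation}\label{commute}
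\Box\,\nabla u=0,\qquad \Box\,(\nabla^2u)^\hh=0 .
\end{equation}
If also $u>0$, the tensors $P=\nabla^2u-u^{-1}du\otimes du$ and $Z=t^2P^\hh+\frac12tu\,g$ satisfy
\begin{equation}\label{PZ}
\Box P^\hh=\frac2u\,(P^2)^\hh,\qquad \Box Z=\frac2u\Big(\big(tP+\tfrac12u\,g\big)^2\Big)^\hh\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
On a Ricci-flat manifold the commutation formulas give $\Box u_a=0$ and $\Box u_{ab}=2R_{acbd}u_{cd}$. By Lemma \ref{cancel}, the hyperhermitian part of the last tensor vanishes. This proves (\ref{commute}). From $\Box u=0$ and $\Box u_a=0$ we get
\[
\Box\Big(\frac{u_au_b}{u}\Big)=-\frac2u\Big(u_{ac}-\frac{u_au_c}{u}\Big)\Big(u_{bc}-\frac{u_bu_c}{u}\Big)=-\frac2u(P^2)_{ab},
\]
which yields the first formula in (\ref{PZ}). Consequently
\[
\Box Z=\frac{2t^2}{u}(P^2)^\hh+2tP^\hh+\frac u2\,g ,
\]
and this is the second formula with the square expanded.
\end{proof}

\section{Bound on $\pa\pa_Ju$}

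In this section we construct the weight used in the monotonicity formula. We write $B_r=B_r(p)$, $V(r)=V(p,r)$ and $\rho=d(p,\cdot)$.

\begin{theorem}\label{weight}
Let $B_1$ be a ball with compact closure in a hyperK\"ahler manifold of dimension $4n$. Let $0<s\le\frac1{16}$ and $t_0=\frac{s^2}{8n}$. There is a smooth positive solution of $\Box u=0$ on $B_1\times[0,1]$ such that
\begin{align}
u(\cdot,t_0)&\ge \frac{c}{V(s)} &&\text{on } B_s,\label{w1}\\
u(\cdot,1)&\le \frac{C}{V(1)} &&\text{on } B_{1/2},\label{w2}\\
|\nabla u|+|(\nabla^2u)^\hh|&\le \frac{C}{V(1)} &&\text{on } \{\tfrac38\le\rho\le\tfrac12\}\times[0,1],\label{w3}\\
t^2(\nabla^2u)^\hh+\tfrac12tu\,g&\ge-\frac{C}{V(1)}\,g &&\text{on } B_{1/2}\times[0,1].\label{w4}
\end{align}
\end{theorem}

\begin{proof}
Choose a smooth $\psi$ with $0\le\psi\le1$, equal to one on $B_{2s}$ and compactly supported in $B_{4s}$. Let $w$ be the minimal non-negative solution of the heat equation on $M$ with initial value $\psi/V(4s)$. It is smooth up to $t=0$, and $\int_Mw(\cdot,t)\le1$ for all $t$. We set
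\begin{equation}
u=w+\frac1{V(1)} .
\end{equation}

The function $1-(\rho^2+8nt)/(4s^2)$ is a subsolution of the heat equation in the barrier sense. It is at most $V(4s)w$ on the parabolic boundary of $B_{2s}\times[0,1]$, and hence on the whole cylinder. At time $t_0$ this gives $V(4s)w\ge\frac12$ on $B_s$. Since $V(4s)\le4^{4n}V(s)$, we obtain (\ref{w1}).

Put $\delta=\frac1{100}$. Inequality (\ref{w2}) follows from (\ref{mv}) with radius $\delta$, together with (\ref{chain}) and $\int_Mw\le1$.

We turn to (\ref{w3}). On $\{\rho>\frac14\}$ the function $w$ vanishes at $t=0$, and so do all $\pa_t^kw=\Delta^kw$. There we extend $w$ by zero to negative times, and it remains a smooth solution. Fix $x$ with $\frac38\le\rho(x)\le\frac12$ and $t\in[0,1]$, and write $Q_r=Q_r(x,t)$. The ball $B_{4\delta}(x)$ lies in $\{\frac14<\rho<\frac34\}$. So the argument for (\ref{w2}) applies at every point of $Q_{3\delta}$ and gives $w\le C/V(1)$ on this cylinder. Applying (\ref{cacc}) to $w$ and then to $\nabla w$, we find
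\begin{equation}
\int_{Q_\delta}\big(|\nabla w|^2+|\nabla^2w|^2\big)\le C\int_{Q_{3\delta}}w^2\le\frac{C}{V(1)} .
\end{equation}
By (\ref{commute}), the function $|\nabla w|^2+|(\nabla^2w)^\hh|^2$ is a subsolution of the heat equation. By (\ref{mv}) and (\ref{chain}), its value at $(x,t)$ is at most $C/V(1)^2$. This is (\ref{w3}).

It remains to prove (\ref{w4}). Let $Z$ be the tensor of Lemma \ref{heat}. It vanishes at $t=0$. From (\ref{w3}) and $u\ge1/V(1)$ we get $Z\ge-C_0V(1)^{-1}g$ on $\{\rho=\frac12\}\times[0,1]$. Hence for $\sigma>0$ the tensor
\[
Z_\sigma=Z+\Big(\frac{C_0}{V(1)}+\sigma+\sigma t\Big)g
\]
is positive definite on the parabolic boundary of the compact set $\{\rho\le\frac12\}\times[0,1]$. By (\ref{PZ}) it satisfies $\Box Z_\sigma\ge\sigma g$.

Suppose that $Z_\sigma$ is not positive definite on this set. Then there is a first time $t>0$ at which it has a unit null vector $X$, at a point $x$ with $\rho(x)<\frac12$. Extend $X$ to a time independent local vector field with $\nabla X(x)=0$. The function $Z_\sigma(X,X)$ is non-negative up to time $t$ and vanishes at $(x,t)$. As $Z_\sigma(X,\cdot)=0$ at that point, we have there
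\[
0\ge\Box\big(Z_\sigma(X,X)\big)=(\Box Z_\sigma)(X,X)\ge\sigma ,
\]
a contradiction. Letting $\sigma\to0$ gives $Z\ge-C_0V(1)^{-1}g$. The left hand side of (\ref{w4}) equals $Z+t^2u^{-1}(du\otimes du)^\hh\ge Z$, so the proof is complete.
\end{proof}

\begin{remark}
For the full Hessian on a Ricci-flat manifold, the right hand side of (\ref{PZ}) contains the term $R_{acbd}u_{cd}$. The constant in (\ref{w4}) would then depend on the curvature we wish to bound. On a Calabi--Yau manifold, projecting to tensors of type $(1,1)$ still leaves the bisectional curvature. By Remark \ref{calabi} this is a real obstruction.
\end{remark}

\section{$L^2$ estimate}

We now show that the energy at one scale controls the energy at all smaller scales.

\begin{theorem}\label{mono}
Let $B_r(p)$ be a ball with compact closure in a hyperK\"ahler manifold of dimension $4n$. Then
\begin{equation}\label{monot}
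E(p,s)\le C\,E(p,r)\qquad\text{for all } 0<s\le r .
\end{equation}
\end{theorem}

\begin{proof}
After rescaling we have $r=1$. For $s\ge\frac1{16}$ the claim follows from the Bishop--Gromov inequality, so let $s<\frac1{16}$. Take $u$ and $t_0$ from Theorem \ref{weight}. Let $0\le\chi\le1$ be a Lipschitz function of $\rho$, equal to one on $B_{3/8}$ and to zero outside $B_{1/2}$, with $|\nabla\chi|\le8$. Consider
\begin{equation}
\Phi(t)=t^2\int\chi\,|R|^2\,u(\cdot,t).
\end{equation}
Using $\pa_tu=\Delta u$, $|R|^2g=4A+S$ and $\tr A=|R|^2$, we compute
\begin{equation}\label{phider}
\begin{aligned}
\Phi'(t)&=\int\chi\,|R|^2\big(t^2\Delta u+2tu\big)\\
&=4\int\chi\,\big\langle A,\;t^2\nabla^2u+\tfrac12tu\,g\big\rangle+t^2\int\chi\,\langle S,\nabla^2u\rangle .
\end{aligned}
\end{equation}
Since $A$ is hyperhermitian, $\nabla^2u$ may be replaced by $(\nabla^2u)^\hh$ in the first term of the last line. Since $A\ge0$, inequality (\ref{w4}) bounds this term from below by
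\[
-\frac{C}{V(1)}\int\chi\,\tr A\ge-C\,E(p,1).
\]
By (\ref{parts}), the second term equals $-t^2\int S(\nabla\chi,\nabla u)$. The integrand vanishes outside $\{\frac38\le\rho\le\frac12\}$. So (\ref{w3}) and $0\le S\le|R|^2g$ bound this term by $CE(p,1)$ in absolute value.

Thus $\Phi'\ge-CE(p,1)$ on $[0,1]$. Integrating from $t_0$ to $1$ and using (\ref{w2}), we get
\[
\Phi(t_0)\le\Phi(1)+C\,E(p,1)\le C\,E(p,1).
\]
On the other hand, (\ref{w1}) and $t_0^2=s^4/(8n)^2$ give $\Phi(t_0)\ge cE(p,s)$. This proves (\ref{monot}).
\end{proof}

\begin{remark}
Price's argument uses a function of $\rho$ in place of $u$. It then needs a nearly Euclidean lower bound for $\Delta\rho$, which is false on collapsed balls. In (\ref{phider}) the Laplacian is absorbed exactly by the time derivative, and the heat flow supplies the factor $1/V(p,s)$ in the definition of $E$.
\end{remark}

\section{Pointwise curvature estimate}

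With Theorem \ref{mono} available, the pointwise bound follows by a classical argument \cite{S84,Na88}. We give it in full to show that no lower volume bound enters.

\begin{theorem}\label{sup}
There are $\eps_0,C_4>0$, depending only on $n$, such that the following holds. If $B_1(p)$ is a ball with compact closure in a hyperK\"ahler manifold of dimension $4n$ and $E(p,1)\le\eps_0$, then $|R|^2\le C_4E(p,1)$ on $B_{1/2}(p)$.
\end{theorem}

\begin{proof}
For $x\in B_{3/4}(p)$ and $s\le\frac14$, Theorem \ref{mono} and (\ref{chain}) give
\begin{equation}\label{allscales}
E(x,s)\le C\,E(x,\tfrac14)\le C_1E(p,1).
\end{equation}
Consider the quantity
\[
\alpha=\big(\tfrac34-\rho\big)^2|R|
\]
on the compact set $\{\rho\le\frac34\}$, where $\rho=d(p,\cdot)$. We may assume that its maximum is positive. Let $x$ be a maximum point, and put
\[
d=\tfrac34-\rho(x),\qquad \kappa=|R|(x),\qquad s=\min\big(\tfrac d{10},\kappa^{-1/2}\big).
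\]
On $B_{d/2}(x)$ we have $\frac34-\rho\ge\frac d2$, and hence $|R|\le4\kappa\le4s^{-2}$. The Bochner inequality $\Delta|R|^2\ge-C|R|^3$ for Ricci-flat metrics therefore gives $\Delta|R|^2\ge-C_2s^{-2}|R|^2$ on $B_s(x)$. So $e^{-C_2t/s^2}|R|^2$ is a subsolution of the heat equation on $Q_s(x,0)$. By (\ref{mv}) and (\ref{allscales}),
\begin{equation}\label{point}
s^4\kappa^2\le C\,E(x,s)\le C_3E(p,1).
\end{equation}
Take $\eps_0=1/(2C_3)$. Then $s^4\kappa^2<1$, which forces $s=d/10$. Now (\ref{point}) says that $\alpha(x)^2\le10^4C_3E(p,1)$. On $B_{1/2}(p)$ we have $|R|\le16\,\alpha(x)$, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

Put $\eps=\min(\eps_0,1/C_4)$. Part (a) is Theorem \ref{sup} for the metric $r^{-2}g$.

For part (b), let $\Sigma=\{x\in B_{r/2}(p):r_x<s\}$. As $s\le r/8$, the ball $B_{4s}(x)$ lies in $B_r(p)$ for every $x\in\Sigma$. If $E(x,2s)\le\eps$ held for such a point, then part (a) would give $|R|^2\le C_4\eps(2s)^{-4}\le s^{-4}$ on $B_s(x)$, that is $r_x\ge s$. Hence
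\begin{equation}\label{heavy}
V(x,2s)\le\frac{16s^4}{\eps}\int_{B_{2s}(x)}|R|^2\qquad\text{for all } x\in\Sigma .
\end{equation}
Choose a maximal family of disjoint balls $B_{2s}(x_j)$ with centres in $\Sigma$. The balls $B_{4s}(x_j)$ cover $\Sigma$. The Bishop--Gromov inequality and (\ref{heavy}) give
\[
\vol(\Sigma)\le2^{4n}\sum_jV(x_j,2s)\le\frac{2^{4n+4}}{\eps}\,s^4\int_{B_r(p)}|R|^2 ,
\]
which is (\ref{codim}). \qed

\begin{remark}
Proposition \ref{compact} controls the curvature at the length scale $\vol(M)^{1/(4n)}$. On a collapsed manifold this scale is much smaller than the diameter. So our results do not by themselves describe the Gromov--Hausdorff limits of compact hyperK\"ahler manifolds of unit diameter.
\end{remark}

\section{Proof of Theorem \ref{growth}}

We first construct a Lipschitz function whose quaternionic Hessian is positive definite. In the K\"ahler case, Ni and Tam \cite{NT03} obtained plurisubharmonic functions from the heat equation and the strong maximum principle for tensors \cite{H86}. We use the same two tools.

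Solve $\Delta v_j=v_j$, with boundary value one, on smooth connected domains exhausting $M$. The solutions are positive. By the Harnack inequality, a subsequence of $v_j/v_j(p)$ converges to a positive solution of $\Delta v=v$ on $M$. Put
\[
f=\log v,\qquad h=(\nabla^2f)^\hh,\qquad \LL=\Delta+2\nabla_{\nabla f}.
\]
The function $u=e^tv$ solves the heat equation. The Li--Yau inequality \cite{LY86} reads $|\nabla f|^2-1\le2n/t$ for all $t>0$, so $|\nabla f|\le1$. For this $u$ we have $P=u\nabla^2f$, and the first formula in (\ref{PZ}) becomes
\begin{equation}\label{Lh}
\LL h=-2\big((\nabla^2f)^2\big)^\hh .
\end{equation}
For a unit vector $X$, the Cauchy--Schwarz inequality then gives
\begin{equation}\label{Lh2}
(\LL h)(X,X)\le-\frac12\sum_{L\in\{1,I,J,K\}}\big(\nabla^2f(LX,LX)\big)^2\le-2\,h(X,X)^2 .
\end{equation}
Below, vectors at a point are extended by parallel transport along radial geodesics. Then $\nabla X=0$ and $\Delta X=0$ at that point.

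\emph{The tensor $h$ is non-negative.} Fix $x\in M$, and put $\rho=d(x,\cdot)$ and $\eta=(r^2-\rho^2)^2$. Suppose that the maximum of $-\eta\,h(X,X)$, over unit vectors based in $\{\rho\le r\}$, is positive and is attained at $(y,X)$. By Calabi's trick \cite{C58} we may treat $\eta$ as smooth at $y$. With $\mu=-h(X,X)$, the relation $\nabla(\eta\mu)=0$ and (\ref{Lh2}) give at $y$
\[
0\ge\LL(\eta\mu)\ge2\eta\mu^2+\mu\,\LL\eta-2\mu\frac{|\nabla\eta|^2}{\eta}.
\]
We have $\LL\eta\ge-16nr^2-8r^3$ and $|\nabla\eta|^2\le16r^2\eta$. So the maximum is at most $C(r^2+r^3)$. Since $\eta(x)=r^4$, letting $r\to\infty$ shows that $h\ge0$ at $x$.

\emph{The tensor $h$ is positive definite.} Let $\tau_k\ge0$ be the sum of its $k$ smallest eigenvalues. At any point, take corresponding orthonormal eigenvectors $X_1,\dots,X_k$. The smooth function $\sum_jh(X_j,X_j)$ touches $\tau_k$ from above, and by (\ref{Lh2}) its image under $\LL$ is non-positive at that point. By the strong maximum principle \cite{C58}, $\tau_k$ vanishes either everywhere or nowhere. Hence $h$ has constant rank.

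Let $Y$ be a smooth local section of $\ker h$. Then $(\nabla_ah)(Y,\cdot)=-h(\nabla_aY,\cdot)$, and therefore
\[
0=\LL\big(h(Y,Y)\big)=(\LL h)(Y,Y)-2\,h(\nabla_aY,\nabla_aY).
\]
Both terms on the right are non-positive, so $\nabla_aY\in\ker h$. Thus $\ker h$ is parallel, and irreducibility leaves only $h>0$ or $h=0$. In the second case the trace of (\ref{Lh}) gives $\nabla^2f=0$. The equation $\Delta f+|\nabla f|^2=1$ then makes $\nabla f$ a non-zero parallel vector field, which is impossible. So $h>0$.

\emph{The volume bound.} By (\ref{exact}), $\Omega_h=\pa\beta$ with $|\beta|\le C$. At each point there is a basis of $(1,0)$-forms, orthogonal and of a fixed length, in which
\[
\Omega=\sum_{i=0}^{n-1}dz_{2i}\wedge dz_{2i+1},\qquad \Omega_h=\sum_{i=0}^{n-1}\lambda_i\,dz_{2i}\wedge dz_{2i+1},\qquad\lambda_i>0 .
\]
Let $\sigma_k$ be the $k$-th elementary symmetric function of the $\lambda_i$. The form $\Omega_h^k\wedge\Omega^{n-k}\wedge\overline\Omega{}^n$ is a non-zero constant multiple of $\sigma_k\,d\!\vol$, and the norm of $\Omega_h^{k-1}\wedge\Omega^{n-k}$ is at most $C\sigma_{k-1}$.

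Let $\chi\ge0$ be equal to one on $B_r(p)$ and to zero outside $B_{2r}(p)$, with $|\nabla\chi|\le1/r$. Since $\pa\Omega_h=0$ and $d\Omega=0$, Stokes' theorem gives, for $1\le k\le n$,
\[
\int\chi\,\Omega_h^k\wedge\Omega^{n-k}\wedge\overline\Omega{}^n=-\int\pa\chi\wedge\beta\wedge\Omega_h^{k-1}\wedge\Omega^{n-k}\wedge\overline\Omega{}^n .
\]
Hence $\int_{B_r(p)}\sigma_k\le Cr^{-1}\int_{B_{2r}(p)}\sigma_{k-1}$. We iterate this, starting from the Monge--Amp\`ere density $\sigma_n$. For $r\ge1$ we obtain
\begin{equation}
0<\int_{B_1(p)}\sigma_n\le Cr^{-n}V(p,2^nr)\le Cr^{-n}V(p,r).
\end{equation}

\emph{The energy is infinite for $n\ge2$.} Since $S\ge0$ is hyperhermitian and $|\nabla f|\le1$, identity (\ref{parts}) with the same $\chi$ gives
\begin{equation}
\int_{B_r(p)}\langle S,h\rangle\le\int\chi\,\langle S,\nabla^2f\rangle\le\frac1r\int_{B_{2r}(p)}|R|^2 .
\end{equation}
If $\int_M|R|^2$ were finite, letting $r\to\infty$ would give $\langle S,h\rangle=0$, and so $S=0$ because $h>0$. But $\tr S=4(n-1)|R|^2$, so $M$ would be flat. This contradicts irreducibility. \qed

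\end{document}
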